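\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}

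\title{A Thoma theorem and a central limit theorem\\ for the characters of the infinite braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend to the infinite braid group Thoma's theorem on the characters of $\sym_\infty$. We show that every extremal character of moderate growth is obtained by colouring the strands at random and evaluating the link invariant of a unitary modular category, up to phases attached to the crossings. This describes all the positive Markov traces with non-zero parameter, and it applies to every unitary solution of the Yang--Baxter equation. The main step is a braided analogue of the Doplicher--Roberts theorem. It implies that the dimensions of objects in unitary braided categories, finite or not, are cyclotomic integers and form a closed subset of the real line. We also determine the Thoma parameters of arbitrary extremal characters, and we prove that all these characters satisfy a central limit theorem.
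\end{abstract}

Let $B_n$ be the \textbf{braid group} on $n$ strands, with generators $\sigma_1,\ldots,\sigma_{n-1}$, and let $B_\infty$ be the union of these groups. A \textbf{character} of a group is a non-negative definite class function equal to $1$ at the identity; it is \textbf{extremal} if it is not a proper convex combination of characters. The quotient of $B_\infty$ by the relations $\sigma_j^2=1$ is the infinite symmetric group $\sym_\infty$, whose extremal characters were found by Thoma \cite{Tho64}. They are multiplicative over disjoint cycles, and their value on a cycle of length $k\geq2$ is
$$\sum_i \alpha_i^k\,\theta_i^{k-1},\qquad\text{with }\alpha_i>0,\quad\sum_i\alpha_i\leq1,\quad\theta_i=\pm1.$$
The restriction of such a character to $\sym_n$ defines a random irreducible character. Kerov and Vershik proved a law of large numbers for it \cite{KV81}, and M\'eliot a central limit theorem \cite{Mel11}; see also \cite{Buf12}. The same holds for the infinite Hecke algebra with parameter $q>0$, and in particular for its positive Markov traces \cite{KV89,Mel11}. Later developments have replaced the Schur functions by Jack or Macdonald functions \cite{BP15,Mat19,CDM23,Gor26}.\bigskip

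The algebra of $\sym_\infty$ and the Hecke algebra are both quotients of $\C B_\infty$, so it is natural to ask for the theory on the braid group itself. Here there is no list of irreducible representations to start from. The positive Markov traces have been determined within particular quotients, namely the Hecke algebras\footnote{The characters of $B_\infty$ correspond to $|q|=1$. For $q>0$, positivity in the Hecke algebra refers to another involution, for which the generators are self-adjoint.} and the Birman--Murakami--Wenzl algebras \cite{Jon87,Wen88,Wen90}. The statistical dimension $d$, which is the inverse of the modulus of the Markov parameter, has been studied for $d^2<6$ by Longo and Rehren \cite{Lon92,Reh95}. The operator algebras attached to a general character were investigated by Gohm and K\"ostler \cite{GK09}, and those attached to a solution of the Yang--Baxter equation by Conti and Lechner \cite{CL21}. To our knowledge, no general classification was available.\bigskip

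The examples come from knot theory. Take simple objects $V_1,\ldots,V_r$ of a unitary modular category $\cF$, a symmetric matrix $(\lambda_{ij})$ of complex numbers of modulus $1$, and positive weights $\alpha_1,\ldots,\alpha_r$ of sum $1$. For $b\in B_n$, set
\begin{equation}\label{modular}
\chi(b)=\sum_{w}\left(\prod_{j=1}^n\frac{\alpha_{w_j}}{d(V_{w_j})}\right)\lambda(b,w)\,J_{\cF}(\widehat b,w).
\end{equation}
The sum runs over the colourings $w\in\{1,\ldots,r\}^n$ of the strands that are constant on the components of the closure $\widehat b$. The factor $J_\cF$ is the Reshetikhin--Turaev invariant, and $\lambda(b,w)$ is the product of the $\lambda_{ij}^{\pm1}$ over the crossings of $b$, according to their colours and signs. We call \eqref{modular} a \textbf{modular character}. Let $\D$ be the set of dimensions of non-zero objects of unitary modular categories. We shall prove the following.
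\begin{enumerate}
\item An extremal character is modular if and only if the rank of the matrix $(\chi(a^{-1}b))_{a,b\in B_n}$ grows at most exponentially (Theorem \ref{mainthoma}). Every positive Markov trace with parameter $z\neq0$ is a mixture of modular characters, and such a trace exists if and only if $1/|z|\in\D$ (Theorem \ref{mainmarkov}).
\item For every extremal character and every $k\geq2$,
$$\chi(\sigma_1\cdots\sigma_{k-1})=\sum_i\alpha_i^k\left(\frac{\theta_i}{d_i}\right)^{k-1},\qquad\text{with }\alpha_i>0,\quad\sum_i\alpha_i\leq1,\quad|\theta_i|=1,\quad d_i\in\D,$$
and all such parameters occur (Theorem \ref{mainthoma}).
\item Every extremal character satisfies a central limit theorem (Theorem \ref{mainclt}).
\end{enumerate}
A modular category has only finitely many simple objects, and the difficulty is to extract this finiteness from positivity alone. This is done in Theorem \ref{mainfibre}: \emph{every finitely generated unitary braided category has a unitary braided functor to the product of a unitary modular category and a category of graded Hilbert spaces.} For symmetric categories, the corresponding statement is the existence of a fibre functor, due to Doplicher and Roberts \cite{DR89}.\bigskip

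In Section \ref{thoma}, we attach to an extremal character a measure on the unit disc and a set of colours. In Section \ref{links}, we turn these colours into objects of a braided category. Section \ref{fibre} contains the proof of Theorem \ref{mainfibre}, and only depends on \S\ref{categories}. We classify the characters in Section \ref{classification}, with applications to Markov traces and to the Yang--Baxter equation, and Section \ref{clt} deals with the fluctuations.

\section{Characters of the infinite braid group and their Thoma measures}\label{thoma}

The tower of algebras used in this section comes from \cite{GK09}; see also \cite{CL21}. The operator $K$ below is the statistics parameter of quantum field theory \cite{FRS89}, and our analysis of its spectrum follows the proofs of Thoma's theorem in \cite{Oko97,GK10}.

\subsection{The tower of relative commutants}

Let $\rho$ be the \textbf{shift} $\sigma_j\mapsto\sigma_{j+1}$. We set
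$$u_n=\sigma_1\cdots\sigma_n\qquad;\qquad c_{n,k}=\rho^{k-1}(u_n)\cdots\rho(u_n)\,u_n.$$
The braid $c_{n,k}\in B_{n+k}$ exchanges a block of $n$ strands with a block of $k$ strands, and $c_{n+l,k}=c_{n,k}\,\rho^n(c_{l,k})$. On $B_n$, the shift coincides with the conjugation by $u_m$ for any $m\geq n$, and also with the conjugation by $\sigma_1^{-1}\cdots\sigma_m^{-1}$.

We fix an extremal character $\chi$. Its GNS representation generates a finite factor $M$, whose trace $\tau$ extends $\chi$. We use the same notation for a braid and for its image in $M$, and we write $\|x\|_2^2=\tau(x^*x)$. The shift extends to a trace-preserving endomorphism of $M$, and by density, $\rho(x)=\lim_m u_mxu_m^{-1}$ in $L^2$ for any $x\in M$. Let
$$A_n=\{x\in M\,\,|\,\,x\sigma_j=\sigma_jx\text{ for all }j>n\}$$
be the commutant of $\rho^n(M)$, and let $E_n:M\to A_n$ be the trace-preserving conditional expectation. Then $A_0=\C$ and $B_n\subset A_n$. For $a\in A_1$, we write $a^{(j)}=\rho^{j-1}(a)$, and we think of it as $a$ placed on the $j$-th strand.

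\begin{lemma}\label{tower}
The following identities hold.
\begin{enumerate}
\item For $x\in A_n$, $\rho^k(x)=c_{n,k}\,x\,c_{n,k}^{-1}$.
\item For $a\in A_1$ and any braid $b$, $b\,a^{(j)}b^{-1}=a^{(b(j))}$, where $b$ acts through its permutation.
\item $E_{n+1}\circ\rho=\rho\circ E_n$. In particular, $\tau(x\rho^n(y))=\tau(x)\tau(y)$ for $x\in A_n$ and $y\in M$.
\item For $y\in A_{n+l}$ and $v=\rho^n(c_{l,k})$, $E_{n+k}(vyv^{-1})=E_n(y)$.
\item For any braid $b$, $E_1(b)$ is in the center of $A_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in A_n$, then $u_mxu_m^{-1}$ does not depend on $m\geq n$. This gives (1) for $k=1$, and one iterates. The same argument applies with the inverse generators, so $\sigma_1a\sigma_1^{-1}=\sigma_1^{-1}a\sigma_1=a^{(2)}$ for $a\in A_1$. Hence $\sigma_j$ exchanges $a^{(j)}$ and $a^{(j+1)}$. It commutes with the other $a^{(l)}$'s, whence (2).

The element $E_n(y)$ is the point of smallest norm in the $L^2$-closed convex hull of the conjugates of $y$ under $\rho^n(B_\infty)$. Since $\rho$ is isometric, $E_{n+1}\rho=\rho E_n$. In particular $E_n\rho^n(y)=\tau(y)$, and (3) follows. For (4), we have $vyv^{-1}=c_{n,k}^{-1}\rho^k(y)c_{n,k}$ by (1). Its image by $E_{n+k}$ is $c_{n,k}^{-1}\rho^k(E_ny)c_{n,k}=E_n(y)$.

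Finally, for $j\geq2$, $a^{(j)}$ commutes with $A_1$, so $E_1(a^{(j)}b)=E_1(ba^{(j)})$. Using this and (2) alternately, we move $a$ along the cycle of $b$ that contains $1$, and we obtain $E_1(ba)=E_1(ab)$. This is (5).
\end{proof}

For $a\in B_m$ and $b\in B_n$, write $a\otimes b=a\rho^m(b)$. By (3), an extremal character is \textbf{multiplicative}: $\chi(a\otimes b)=\chi(a)\chi(b)$. Conversely, let $\chi=\int\psi\,P(d\psi)$ be the decomposition of a multiplicative character in extremal ones. Then
$$\int|\psi(b)|^2\,P(d\psi)=\chi(b\otimes b^{-1})=|\chi(b)|^2,$$
so $P$ is a Dirac mass. Thus, \emph{a character is extremal if and only if it is multiplicative}.

\subsection{The Thoma measure}\label{measure}

By Lemma \ref{tower}, the operator $K=E_1(\sigma_1)$ is central in $A_1$, and for $a\in A_1$,
\begin{equation}\label{markovmove}
E_n\big(\sigma_n\,a^{(n+1)}\big)=(aK)^{(n)}\qquad;\qquad E_n\big(\sigma_n^{-1}a^{(n+1)}\big)=(aK^*)^{(n)}.
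\end{equation}
We call \textbf{Thoma measure} of $\chi$ the spectral measure $\mu_\chi$ of $K$ with respect to $\tau$. By \eqref{markovmove}, it is the probability measure on the closed unit disc with moments
\begin{equation}\label{moments}
\int z^k\,\overline z^{\,l}\,\mu_\chi(dz)=\chi\big(\sigma_1\cdots\sigma_k\,\sigma_{k+1}^{-1}\cdots\sigma_{k+l}^{-1}\big).
\end{equation}
Let $p_0$ be the projection on the kernel of $K$, and $\gamma=\tau(p_0)=\mu_\chi(\{0\})$.

\begin{proposition}\label{atomic}
There is a finite or countable family $(p_i)_{i\in I}$ of orthogonal minimal projections of $A_1$ with sum $1-p_0$. If $\alpha_i=\tau(p_i)$ and $Kp_i=\kappa_ip_i$, then $0<|\kappa_i|\leq\alpha_i$.
\end{proposition}

\begin{proof}
Let $v$ be a central unitary of $A_1$ with $vK=|K|$. For any projection $p\in A_1$,
$$\tau(p|K|)=\tau\big(vp\,\sigma_1\,p^{(2)}\big)=\tau\big(p\,p^{(2)}\,v\sigma_1\big)\leq\tau\big(p\,p^{(2)}\big)=\tau(p)^2.$$
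So, below the spectral projection $\{|K|\geq\eps\}$, all non-zero projections have trace at least $\eps$, and the corresponding summand of $A_1$ is finite-dimensional. Both claims follow.
\end{proof}

The elements of $I$ will be called \textbf{colours}. We set $d_i=\alpha_i/|\kappa_i|$ and $\theta_i=\kappa_i/|\kappa_i|$, so that
\begin{equation}\label{thomameasure}
\mu_\chi=\gamma\,\delta_0+\sum_{i\in I}\alpha_i\,\delta_{\alpha_i\theta_i/d_i}.
\end{equation}
For a word $w\in I^n$, we write
$$p_w=p_{w_1}^{(1)}\cdots p_{w_n}^{(n)}\qquad;\qquad t_w=\prod_{j=1}^n\frac{\alpha_{w_j}}{d_{w_j}}.$$
The $p_w$'s are non-zero orthogonal projections, and $b\,p_w=p_{b\cdot w}\,b$ for $b\in B_n$.

Let $g_n(\chi)$ be the dimension of the image of $\C B_n$ in $M$, that is, the rank of $(\chi(a^{-1}b))_{a,b\in B_n}$. We say that $\chi$ has \textbf{moderate growth} if $g_n(\chi)\leq C^n$ for some constant $C$. The factorial bound in the next proof is adapted from an argument of Etingof and Penneys \cite{EP24}.

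\begin{lemma}\label{growth}
If $\chi$ has moderate growth, then $\gamma=0$ and $I$ is finite.
\end{lemma}

\begin{proof}
Suppose that $\gamma>0$, and let $P_n=p_0^{(1)}\cdots p_0^{(n)}$, which commutes with $B_n$. For $1\leq k\leq n$, set $v_k=\sigma_k\cdots\sigma_{n-1}$. As $v_k^{-1}\sigma_jv_k=\sigma_{j-1}$ for $k<j<n$, we have $v_l^{-1}v_k\in B_{n-1}\sigma_{n-1}B_{n-1}$ for $k<l$. Since $p_0K=0$, \eqref{markovmove} gives $E_{n-1}(v_l^{-1}v_kP_n)=0$. Hence the $n$ subspaces $v_k\,\C B_{n-1}P_n$ are orthogonal. Each has the dimension of $\C B_{n-1}P_{n-1}$, because $\|xP_n\|_2^2=\gamma\|xP_{n-1}\|_2^2$ for $x\in A_{n-1}$. By induction, $g_n(\chi)\geq n!$.

Suppose now that there are at least $r$ colours, and take a word $w$ that contains $m$ times each of $r$ colours. Elements $b\,p_w$ with different words $b\cdot w$ are orthogonal. So $g_{rm}(\chi)\geq(rm)!/(m!)^r$, and letting $m$ go to infinity, we get $r\leq C$.
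\end{proof}

\section{Unitary braided categories and a link with knot invariants}\label{links}

\subsection{Unitary braided categories}\label{categories}

By a \textbf{unitary braided category}, we mean a small rigid $\mathrm C^*$-tensor category $\cC$ with direct sums, subobjects and a simple unit $\one$, endowed with a braiding $c_{X,Y}$ that is unitary. We recall the basic facts from \cite{LR97,Mug00}. Such a category is semisimple, with finite-dimensional spaces of morphisms. Its set $\Irr\cC$ of classes of simple objects may be infinite. We say that $\cC$ is \textbf{finitely generated} if there is an object $G$ such that every simple object occurs in a tensor product of copies of $G$ and of its dual $\overline G$.

The standard solutions of the conjugate equations define positive traces $\Tr_X$ on the algebras $\End(X)$, partial traces, and a \textbf{dimension} $d(X)=\Tr_X(1)$, which is additive and multiplicative. One has $\dim\End(X)\leq d(X)^2$. We write $\tr_X=\Tr_X/d(X)$ and $\|f\|_2^2=\tr(f^*f)$. The \textbf{twist} $\theta_X=(\id\otimes\Tr_X)(c_{X,X})$ is unitary and makes $\cC$ a ribbon category. Hence there is a Reshetikhin--Turaev invariant $J_\cC$ of framed oriented links coloured by objects, which is additive in each colour \cite{Tur94}. The second Reidemeister move gives, for $f\in\End(X\otimes W)$,
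\begin{equation}\label{slide}
(\tr_X\otimes\id)\big[(c_{Z,X}\otimes1_W)(1_Z\otimes f)(c_{Z,X}^{-1}\otimes1_W)\big]=1_Z\otimes(\tr_X\otimes\id)(f).
\end{equation}
A non-standard solution of the conjugate equations multiplies the twist by a positive operator different from $1$. Therefore, unitary braided tensor functors preserve the standard solutions, and with them the traces, dimensions, twists and link invariants.

If $\Irr\cC$ is finite, $\cC$ is a \textbf{fusion category}. It is \textbf{modular} if moreover the matrix of the invariants of the Hopf link is invertible. Any unitary braided fusion category embeds in a unitary modular category, namely its Drinfeld center \cite{Mug03}. The dimensions in such a category are cyclotomic integers \cite[\S8]{ENO05}; in particular, the set $\D$ is countable.

\begin{example}
Let $\lambda:\Z^l\times\Z^l\to\mathrm U(1)$ be a symmetric bicharacter. We denote by $\cP_\lambda$ the category of finite-dimensional $\Z^l$-graded Hilbert spaces, where the braiding is the flip multiplied by $\lambda(x,y)$ in degree $(x,y)$. Its simple objects $\C_x$ have dimension $1$, and its link invariant is the product of the factors $\lambda(x,y)^{\pm1}$ over the crossings.
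\end{example}

\subsection{From categories to characters}

Let $\mathbf X=(X_i)_{i\in I}$ be a finite or countable family of simple objects of $\cC$, with dimensions $d_i$ and twists $\theta_i$, and let $\alpha=(\alpha_i)_{i\in I}$ be positive weights of sum $1$. With $t_w$ as before, and with the blackboard framing on the closures, we set for $b\in B_n$
\begin{equation}\label{categorical}
\chi_{\mathbf X,\alpha}(b)=\sum_{w\in I^n\,|\,b\cdot w=w}t_w\,J_\cC(\widehat b,w).
\end{equation}
This does not depend on $n$, because an additional strand contributes a factor $\sum_i\alpha_i=1$. Write $X_w=X_{w_1}\otimes\cdots\otimes X_{w_n}$. The group $B_n$ acts unitarily on the direct sum of the $X_w$'s over an orbit of words, and \eqref{categorical} is a positive combination of the traces of these actions. So $\chi_{\mathbf X,\alpha}$ is a character. It is multiplicative, hence extremal. The braids in \eqref{moments} close into unknots with framing $k-l$, so its Thoma measure is $\sum_i\alpha_i\,\delta_{\alpha_i\theta_i/d_i}$.

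The modular characters \eqref{modular} are exactly the $\chi_{\mathbf X,\alpha}$'s for which $I$ is finite and $\cC=\cF\boxtimes\cP_\lambda$ with $\cF$ modular.

\begin{example}
Let $\cF$ be the category of Hilbert spaces, with $\lambda_{ii}=\pm1$ and $\lambda_{ij}=1$ for $i\neq j$. Then \eqref{modular} gives Thoma's characters with finitely many parameters of sum $1$.
\end{example}

\subsection{From characters to categories}

We return to an arbitrary extremal character $\chi$, with the notation of \S\ref{measure}.

\begin{proposition}\label{reconstruction}
There is a unitary braided category $\cC_\chi$, generated by simple objects $(X_i)_{i\in I}$ of dimensions $d_i$ and twists $\theta_i$, such that
\begin{equation}\label{linkinvariant}
\tau(b\,p_w)=t_w\,J_{\cC_\chi}(\widehat b,w)\qquad\text{whenever }b\cdot w=w.
\end{equation}
Moreover, for $w\in I^n$, there is an embedding of $*$-algebras $\End(X_w)\to p_wA_np_w$ that preserves the normalized traces. If $\gamma=0$, then $\chi=\chi_{\mathbf X,\alpha}$.
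\end{proposition}

\begin{proof}
We construct a link invariant, we prove that it is reflection positive, and we take a quotient of the category of tangles.\medskip

\noindent\emph{Step 1: the invariant.} We use the coloured form of the theorems of Alexander and Markov \cite{Mur93}. Any oriented link coloured by $I$ is the closure of a pair $(b,w)$ with $b\cdot w=w$, and two such pairs have isotopic closures if and only if they are related by moves
$$(b,w)\leftrightarrow(aba^{-1},a\cdot w)\qquad;\qquad(b,w)\leftrightarrow(b\sigma_n^{\pm1},ww_n),\qquad\text{with }a,b\in B_n.$$
The quantity $\tau(bp_w)/t_w$ is unchanged by the first move. By \eqref{markovmove}, the second move multiplies it by $\theta_{w_n}^{\pm1}$, while the framing of a component of colour $w_n$ changes by $\pm1$. So this quantity is an invariant $J$ of framed coloured links. By Lemma \ref{tower}, $J$ is multiplicative over split unions. It is changed into its complex conjugate by a reflection followed by the reversal of all orientations, since this replaces $b$ by $b^{-1}$.\medskip

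\noindent\emph{Step 2: positivity.} Consider the category whose morphisms are the linear combinations of framed oriented tangles coloured by $I$. It has an antilinear involution: $T^*$ is the reflection of $T$ in a horizontal plane, with reversed orientation. Write $\Tr T$ for the value of $J$ on the closure of $T$. We claim that the hermitian form $\Tr(S^*T)$ is non-negative on each space of morphisms.

The closure of $S^*T$ does not change if we compose both $S$ and $T$ with the same braid, or if we bend an outermost endpoint of both from the top to the bottom, or conversely. We can therefore suppose that all the incoming endpoints are at the bottom and all the outgoing ones at the top. Their colours form two words $w$ and $w'$ of the same length $n$.

Such a tangle $T$ is the \emph{partial closure} of a braid. That is, there are a word $u\in I^k$ and a braid $b\in B_{n+k}$ with $b\cdot wu=w'u$, such that $T$ is obtained by closing the last $k$ strands of $b$. This is Alexander's argument: cut the descending parts of a diagram into arcs that have only overcrossings or only undercrossings, and pull each arc to the right, above or below the rest of the diagram. The framing is then adjusted with curls. For such a presentation of $T$, we set
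$$y=\frac{b\,p_{wu}}{t_u}\qquad;\qquad x_T=E_n(y)\in p_{w'}A_np_w.$$
The pair $(b^{-1},u)$ presents $T^*$, and gives $x_{T^*}=x_T^*$. If $w=w'$, then $\Tr T=\tau(x_T)/t_w$. Now let $T'$ be a tangle starting from $w'$, presented by $(b',u')$ with $u'\in I^l$, and let $y'$ be the corresponding element. With $v=\rho^n(c_{l,k})$, the tangle $T'T$ is presented by $(vb'v^{-1}b,\,uu')$. By Lemma \ref{tower} (4), this presentation gives
$$x_{T'T}=E_n\big(vy'v^{-1}y\big)=E_n\big(E_{n+k}(vy'v^{-1})\,y\big)=x_{T'}\,x_T.$$
Consequently, for any presentations of $S$ and $T$,
\begin{equation}\label{gram}
\Tr(S^*T)=\tau(x_S^*x_T)/t_w.
\end{equation}
This proves the claim. Applied to two presentations of the same tangle, it also shows that $x_T$ only depends on $T$.\medskip

\noindent\emph{Step 3: the category.} By the Cauchy--Schwarz inequality, $\Tr(f^*f)=0$ if and only if $\Tr(gf)=0$ for all $g$. These morphisms form a tensor ideal stable under $*$, and we take the quotient. By multiplicativity of $J$, $\End(\one)=\C$. If $f_1,\ldots,f_k$ are orthonormal in $\Hom(\one,W)$, then $\sum_jf_jf_j^*$ is a projection of trace $k$, so $k\leq\Tr1_W$. By duality, all the spaces of morphisms are finite-dimensional. As the trace is positive and faithful, we have a $\mathrm C^*$-category, and we add direct sums and subobjects to obtain $\cC_\chi$. It is rigid, and the crossings give a unitary braiding.

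By \eqref{gram}, $T\mapsto x_T$ is the announced embedding. As $p_i$ is minimal, the object $X_i$ given by one upward point of colour $i$ is simple. Its two cups both have squared norm $\tau(p_i)/t_i=d_i$, so they form a standard solution, and $J_{\cC_\chi}=J$. Finally, $\tau(bp_w)=0$ if $b\cdot w\neq w$, and $\sum_{w\in I^n}p_w=1$ if $\gamma=0$. This gives the last assertion.
\end{proof}

\section{A fibre functor theorem for unitary braided categories}\label{fibre}

The category $\cC_\chi$ may have infinitely many simple objects, even when there is only one colour. The goal of this section is the following result.

\begin{theorem}\label{mainfibre}
Let $\cC$ be a finitely generated unitary braided category. There exist a unitary modular category $\cF$, an integer $l\geq0$, a symmetric bicharacter $\lambda$ of $\Z^l$, and a unitary braided tensor functor
$$\cC\longrightarrow\cF\boxtimes\cP_\lambda.$$
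\end{theorem}

We first remove the symmetric part of $\cC$. We then show that a simple object whose double braiding with a generator is close to the identity must be invertible. Lastly, a random walk produces enough such objects to leave only finitely many simple objects up to invertible ones.

\subsection{Monodromy and condensation}

The \textbf{monodromy} of two objects is the unitary $m_{X,Y}=c_{Y,X}c_{X,Y}$, and we set $s(X,Y)=\tr(m_{X,Y})$. This function is symmetric, $s(\overline X,Y)=\overline{s(X,Y)}$, and $|s(X,Y)|\leq1$. Moreover, $s(X,Y)=1$ if and only if $m_{X,Y}=1$. If $Y$ is simple, then
\begin{equation}\label{encircle}
(\tr_X\otimes\id)(m_{X,Y})=s(X,Y)\,1_Y\qquad;\qquad s(X\otimes X',Y)=s(X,Y)\,s(X',Y).
\end{equation}
To a non-zero object $X$, we associate the probability measure $\pi_X(Z)=\dim\Hom(Z,X)\,d(Z)/d(X)$ on $\Irr\cC$. For all $X$ and $Y$,
\begin{equation}\label{average}
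s(X,Y)=\sum_{Z\in\Irr\cC}\pi_X(Z)\,s(Z,Y).
\end{equation}

An object is \textbf{transparent} if its monodromy with every object is trivial; it suffices to check this on generators. The twist of a simple transparent object is $\pm1$. We call \textbf{boson} a transparent object with trivial twist, and we say that $\cC$ is \textbf{reduced} if $\one$ is its only simple boson. We need the following theorem of M\"uger \cite[\S3--4]{Mug00}, which rests on \cite{DR89} and does not require $\Irr\cC$ to be finite; see also \cite{Bru00}.

\begin{theorem}[M\"uger]\label{condensation}
For any unitary braided category $\cC$, there are a unitary braided category $\cC'$ and a unitary braided tensor functor $F:\cC\to\cC'$ such that:
\begin{enumerate}
\item every object of $\cC'$ is a subobject of some $F(Y)$;
\item $F$ sends every boson to a multiple of $\one$;
\item if $Y$ is simple, then all the simple summands of $F(Y)$ have the same dimension.
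\end{enumerate}
\end{theorem}

We call $\cC'$ the \textbf{condensation} of $\cC$. It is finitely generated if $\cC$ is. It is also reduced. Indeed, let $T$ be a simple boson of $\cC'$, contained in $F(Y)$ with $Y$ simple. Applying $F$ to the first identity in \eqref{encircle} and restricting to $T$, we get $s(X,Y)=1$ for all $X$. Similarly $\theta_Y=\theta_T=1$. So $Y$ is a boson, and $T\simeq\one$.

It is therefore enough to prove Theorem \ref{mainfibre} for a reduced category. \emph{Until the end of that proof, $\cC$ is reduced and finitely generated.} We choose a generator $G$ that contains $\one$, and we set
$$X=\overline G\otimes G\qquad;\qquad d=d(X).$$
Then $X$ is self-dual, every simple object $Y$ occurs in a power of $X$, and $s(X,Y)=|s(G,Y)|^2$ belongs to $[0,1]$. It equals $1$ only if $Y$ is transparent.

\begin{lemma}\label{adjoint}
If $Y$ is simple, the only transparent simple summand of $\overline Y\otimes Y$ is $\one$.
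\end{lemma}

\begin{proof}
If $T$ is such a summand, then $Y$ is contained in $Y\otimes T$, whose twist is the scalar $\theta_Y\theta_T$. So $\theta_T=1$, and $T$ is a boson.
\end{proof}

\subsection{Almost transparent objects are invertible}

An object $Y$ is \textbf{invertible} if $\overline Y\otimes Y\simeq\one$. The next estimate is the heart of the paper. Its model is the commutator inequality in the classical proofs of Jordan's theorem on finite linear groups.

\begin{proposition}\label{gap}
There is $\eps\in(0,1)$ such that every simple object $Y$ with $s(X,Y)>1-\eps$ is invertible.
\end{proposition}

\begin{proof}
When $U$ runs over the simple summands of $X$, the products $\overline U\otimes U$ contain finitely many simple objects $Z\neq\one$. By Lemma \ref{adjoint}, there is $\delta\in(0,1]$ such that $s(X,Z)\leq1-\delta$ for all of them. We take $\eps=\delta/(8d^2)$.

Let $Y$ be simple with $s(X,Y)>1-\eps$, so that $\|m_{X,Y}-1\|_2^2\leq2\eps$. If $W$ is a simple summand of $X\otimes Y$, then $Y\subset X\otimes W$, so $d(Y)\leq d\cdot d(W)$. Thus every minimal projection of $\End(X\otimes Y)$ has normalized trace at least $d^{-2}$, and in operator norm,
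\begin{equation}\label{opnorm}
\|m_{X,Y}-1\|\leq d\sqrt{2\eps}.
\end{equation}
Notice that this bound does not involve the dimension of $Y$.

Fix a simple summand $U$ of $X$, and set
$$f=m_{U,Y}-s(U,Y)\in\End(U\otimes Y)\qquad;\qquad v=m_{X,U}\otimes1_Y\in\End(X\otimes U\otimes Y).$$
We shall bound the commutator of $v$ and $1_X\otimes f$ from both sides.\medskip

\noindent\emph{Upper bound.} By naturality, $1_X\otimes f$ commutes with
$$m_{X,U\otimes Y}=(c_{U,X}\otimes1_Y)(1_U\otimes m_{X,Y})(c_{X,U}\otimes1_Y).$$
By \eqref{opnorm}, this unitary is at distance at most $d\sqrt{2\eps}$ from $v$. Hence,
\begin{equation}\label{upper}
\|[v,1_X\otimes f]\|_2^2\leq8d^2\eps\,\|f\|_2^2=\delta\,\|f\|_2^2.
\end{equation}

\noindent\emph{Lower bound.} Let $f'=(\tr_X\otimes\id)(v(1_X\otimes f)v^*)$, so that
$$\|[v,1_X\otimes f]\|_2^2=2\|f\|_2^2-2\,\mathrm{Re}\tr(f^*f').$$
Let $R:\one\to\overline U\otimes U$ be the standard morphism. For $g\in\End(U\otimes Y)$, we bend the incoming strand $U$ and define
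$$\widetilde g=(1_{\overline U}\otimes g)(R\otimes1_Y)\in\Hom(Y,\overline U\otimes U\otimes Y).$$
This map preserves the scalar products $\Tr(g_1^*g_2)$. We claim that
\begin{equation}\label{multiplier}
\widetilde{f'}=(L\otimes1_Y)\,\widetilde f,\qquad\text{where }L=(\tr_X\otimes\id)\big(m_{X,\overline U\otimes U}\big).
\end{equation}
In pictures, the closed strand $X$ in $f'$ is a loop around the two strands $U$ of $f$. To check it algebraically, omit the identity morphisms and write $m_{X,\overline U\otimes U}=c_{\overline U,X}\,m_{X,U}\,c_{X,\overline U}$. By naturality this monodromy fixes $1_X\otimes R$, so $c_{X,\overline U}\,R=m_{X,U}^{-1}\,c_{\overline U,X}^{-1}\,R$. Since $c_{X,\overline U}$ and $f$ act on different factors,
$$m_{X,\overline U\otimes U}\,f\,R=c_{\overline U,X}\,\big(m_{X,U}\,f\,m_{X,U}^{-1}\big)\,c_{\overline U,X}^{-1}\,R$$
as morphisms from $X\otimes Y$ to $X\otimes\overline U\otimes U\otimes Y$. Taking the partial trace over $X$ and using \eqref{slide}, we obtain \eqref{multiplier}.

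By \eqref{encircle}, $L$ acts by the scalar $s(X,Z)$ on the isotypic component of type $Z$ of $\overline U\otimes U$. The component of type $\one$ is the range of $R$, and
$$(R^*\otimes1_Y)\,\widetilde f=(\Tr_U\otimes\id)(f)=0,$$
again by \eqref{encircle}. On the other components, $L\leq1-\delta$. So $\tr(f^*f')\leq(1-\delta)\|f\|_2^2$, and
\begin{equation}\label{lower}
\|[v,1_X\otimes f]\|_2^2\geq2\delta\,\|f\|_2^2.
\end{equation}

Comparing \eqref{upper} and \eqref{lower}, we get $f=0$. Thus $m_{U,Y}$ is a scalar, and $s(\overline Y\otimes Y,U)=|s(Y,U)|^2=1$. This holds for every simple summand $U$ of $X$, so $\overline Y\otimes Y$ is transparent. By Lemma \ref{adjoint}, it is a multiple of $\one$, and the multiplicity is $1$ because $Y$ is simple.
\end{proof}

\subsection{A random walk on the simple objects}

Let $N_{YZ}$ be the multiplicity of $Z$ in $Y\otimes X$; this matrix is symmetric. The measure $\pi_n=\pi_{X^{\otimes n}}$ is the law at time $n$ of the Markov chain on $\Irr\cC$ that starts from $\one$ and has transition probabilities
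$$P(Y,Z)=\frac{N_{YZ}\,d(Z)}{d\cdot d(Y)}.$$
For the representations of a compact group, these are measures of Schur--Weyl type. The next lemma is the amenability of unitary braided categories, due to Longo and Roberts \cite[\S5]{LR97}. We include a short proof.

\begin{lemma}\label{amenable}
One has $\limsup_{n\to\infty}\pi_n(\one)^{1/n}=1$.
\end{lemma}

\begin{proof}
Identify $\overline X$ with $X$ by a unitary, and let $e\in\End(X\otimes X)$ be the projection on the range of the standard morphism $\one\to X\otimes X$. Both normalized partial traces of $e$ equal $d^{-2}$. So both partial traces of $a=d^2e-1$ vanish, and $\|a\|_2\leq d$. For $1\leq j\leq n$, we define in $\End(X^{\otimes(n+1)})$
$$a_j=v_j\,\big(1_X^{\otimes(n-1)}\otimes a\big)\,v_j^*,\qquad\text{with }v_j=1_X^{\otimes(j-1)}\otimes c_{X^{\otimes(n-j)},X}\otimes1_X.$$
By \eqref{slide}, the partial trace of $a_j$ over the first $j$ factors is zero, whereas $a_k$ acts trivially on these factors for $k>j$. So the $a_j$'s are orthogonal. If $H$ commutes with $\End(X^{\otimes n})\otimes1_X$, then $\tr(Ha_j)$ does not depend on $j$, and Bessel's inequality gives
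$$|\tr(Ha_n)|\leq\frac{d}{\sqrt n}\,\|H\|.$$
Let $q_{n,Y}$ be the isotypic projection of type $Y$ in $X^{\otimes n}$. The projections $H_{YZ}=(q_{n,Y}\otimes1_X)\,q_{n+1,Z}$ are orthogonal and have the required commutation property. Since $q_{n+1,Z}(1\otimes e)=q_{n-1,Z}\otimes e$, we find
$$\tr(H_{YZ})=\pi_n(Y)P(Y,Z)\qquad;\qquad d^2\tr\big(H_{YZ}(1\otimes e)\big)=\pi_{n-1}(Z)P(Z,Y).$$
Taking $H=\sum\pm H_{YZ}$, we see that these two probability measures on pairs $(Y,Z)$ are at $\ell^1$-distance at most $d/\sqrt n$. Therefore the sum of their geometric means tends to $1$:
$$\frac1d\sum_{Y,Z}N_{YZ}\sqrt{\pi_n(Y)}\sqrt{\pi_{n-1}(Z)}\longrightarrow1.$$
So the symmetrized transition matrix $N/d$ has norm $1$ on $\ell^2(\Irr\cC)$. For an irreducible reversible Markov chain, this norm equals $\limsup_nP^n(\one,\one)^{1/n}$; see \cite[\S10]{Woe00}.
\end{proof}

Let $\Gamma\subset\Irr\cC$ be the abelian group of invertible objects. It acts on $\Irr\cC$ by tensor product.

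\begin{proposition}\label{orbits}
The group $\Gamma$ has finitely many orbits on $\Irr\cC$.
\end{proposition}

\begin{proof}
Take $\eps$ as in Proposition \ref{gap}. By Lemma \ref{amenable}, we can fix $n$ such that $\pi_n(\one)>2(1-\eps)^n$. For two simple objects $Y$ and $Y'$, we compute $s(X^{\otimes n},Y\otimes\overline{Y'})$ by decomposing either of its arguments. By \eqref{encircle} and \eqref{average},
\begin{equation}\label{twoways}
\sum_W\pi_{Y\otimes\overline{Y'}}(W)\,s(X,W)^n=\sum_Z\pi_n(Z)\,s(Z,Y)\,\overline{s(Z,Y')}.
\end{equation}
The support of $\pi_n$ is finite and $|s|\leq1$. Hence we can split $\Irr\cC$ into finitely many classes, in such a way that $|s(Z,Y)-s(Z,Y')|\leq\pi_n(\one)/2$ for all $Z$ in this support whenever $Y$ and $Y'$ are in the same class. For such a pair, the real number \eqref{twoways} is at least
$$\sum_Z\pi_n(Z)\,|s(Z,Y)|^2-\frac{\pi_n(\one)}2\geq\frac{\pi_n(\one)}2>(1-\eps)^n.$$
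So some simple summand $W$ of $Y\otimes\overline{Y'}$ satisfies $s(X,W)>1-\eps$. It is invertible by Proposition \ref{gap}, and then $Y\simeq W\otimes Y'$.
\end{proof}

\subsection{Construction of the functor}

If $g\in\Gamma$ and $Y$ is simple, then $g\otimes Y$ is simple, so $m_{g,Y}$ is the scalar $s(g,Y)$. It follows that $s(g,W)=s(g,Y)\,s(g,Y')$ for every simple summand $W$ of a product $Y\otimes Y'$ of simple objects. Let $\cC_0$ be the full tensor subcategory generated by the objects $\overline Y\otimes Y$ with $Y$ simple. The monodromy between $\Gamma$ and $\cC_0$ is trivial.

\begin{lemma}\label{finiteadjoint}
The category $\cC_0$ has finitely many simple objects.
\end{lemma}

\begin{proof}
Let $k$ be the number of orbits of $\Gamma$, and $\Gamma_0=\Gamma\cap\Irr\cC_0$. For $g\in\Gamma_0$, the function $s(g,\cdot)$ is constant on each orbit. Its values form a subgroup of $\mathrm U(1)$ with at most $k$ elements, so there are finitely many such functions. Two elements of $\Gamma_0$ with the same function differ by a transparent invertible object. There are at most two of these, because $\cC$ is reduced and the twist is a homomorphism from their group to $\{\pm1\}$. Thus $\Gamma_0$ is finite. Finally, if $Y\simeq g\otimes Y'$ with $Y,Y'\in\Irr\cC_0$ and $g\in\Gamma$, then $g\subset Y\otimes\overline{Y'}$ is in $\Gamma_0$. So $\cC_0$ has at most $k\,|\Gamma_0|$ simple objects.
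\end{proof}

\begin{proof}[Proof of Theorem \ref{mainfibre}]
We use the universal grading of \cite{GN08}. Declare two simple objects $Y$ and $Y'$ equivalent if $Y\otimes\overline{Y'}$ is in $\cC_0$, that is, if $Y\subset Z\otimes Y'$ for some $Z\in\Irr\cC_0$. All the summands of a product of two simple objects are equivalent, and the classes form a finitely generated abelian group $\Lambda$. Each class is finite by Lemma \ref{finiteadjoint}. Dividing $\Lambda$ by its torsion, we obtain a grading
$$\deg:\Irr\cC\to\Z^l$$
which is surjective and has finite fibres.

By Proposition \ref{orbits}, $\deg\Gamma$ has finite index in $\Z^l$. So there are an integer $\nu\geq1$ and objects $g_1,\ldots,g_l\in\Gamma$ whose degrees are $\nu$ times the basis vectors. Each $s(g_i,\cdot)$ is a character of $\Lambda$. Replacing the $g_i$'s by a common power, we can suppose that these characters are trivial on the torsion, so that
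$$s(g_i,Y)=\prod_{j=1}^l\beta_{ij}^{(\deg Y)_j}$$
for some phases $\beta_{ij}$. We have $\beta_{ij}^\nu=s(g_i,g_j)=\beta_{ji}^\nu$. Hence, after replacing $g_i$ by $g_i^{\otimes\nu}$ and $\nu$ by $\nu^2$, we can suppose that $(\beta_{ij})$ is symmetric.

Choose a symmetric matrix with $\lambda_{ij}^{2\nu}=\beta_{ij}$, and set $\lambda(x,y)=\prod_{i,j}\lambda_{ij}^{x_iy_j}$. Let $\cC^\lambda$ be the tensor category $\cC$ with the new unitary braiding
$$\lambda(\deg Y,\deg Y')^{-1}\,c_{Y,Y'}.$$
In $\cC^\lambda$, the $g_i$'s are transparent, so their squares are bosons. As the fibres of the grading are finite, there are finitely many simple objects up to multiplication by powers of these squares. By Theorem \ref{condensation}, the condensation $F:\cC^\lambda\to\cF_0$ therefore takes its values in a fusion category. The functor defined on homogeneous objects by
$$Y\mapsto F(Y)\boxtimes\C_{\deg Y}$$
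is a unitary tensor functor from $\cC$ to $\cF_0\boxtimes\cP_\lambda$. It is braided, because the two factors $\lambda^{\pm1}$ cancel. It remains to embed $\cF_0$ in its Drinfeld center $\cF$.
\end{proof}

Applying the theorem to the subcategory generated by one object, we get:

\begin{corollary}\label{cyclotomic}
In any unitary braided category, the dimension of a non-zero object belongs to $\D$. In particular, it is a cyclotomic integer.
\end{corollary}

This applies to the statistical dimensions of the sectors with finite statistics of a conformal net, whether or not the net is rational. The unitarity of the braiding cannot be dropped: the representations of $\mathrm{SU}_q(2)$ with $0<q<1$ form a braided $\mathrm C^*$-tensor category, whose generator has the arbitrary dimension $q+q^{-1}>2$.

\section{Thoma's theorem for the braid group and Markov traces}\label{classification}

\subsection{The classification}

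\begin{theorem}\label{mainthoma}
The Thoma measures of the extremal characters of $B_\infty$ are exactly the measures
$$\gamma\,\delta_0+\sum_i\alpha_i\,\delta_{\alpha_i\theta_i/d_i},\qquad\text{with }\gamma\geq0,\quad\alpha_i>0,\quad\gamma+\sum_i\alpha_i=1,\quad|\theta_i|=1,\quad d_i\in\D.$$
For an extremal character $\chi$, the following are equivalent:
\begin{enumerate}
\item $\chi$ has moderate growth;
\item $0$ is not in the support of $\mu_\chi$;
\item $\chi$ is a modular character.
\end{enumerate}
Finally, $\mu_\chi(\{0\})=0$ if and only if $\chi$ is of the form \eqref{categorical}. In this case, $\chi$ is a limit of modular characters, uniformly on each $B_n$.
\end{theorem}

\begin{proof}
We start with the equivalences. Lemma \ref{growth} and \eqref{thomameasure} show that (1) implies (2). If (2) holds, then $\gamma=0$, and $I$ is finite since the numbers $\alpha_i\geq|\kappa_i|$ are bounded from below. By Proposition \ref{reconstruction}, $\chi=\chi_{\mathbf X,\alpha}$ in the finitely generated category $\cC_\chi$. The functor of Theorem \ref{mainfibre} sends $X_i$ to a direct sum of simple objects $X_{i,a}$ of $\cF\boxtimes\cP_\lambda$. Give to $X_{i,a}$ the weight $\alpha_i\,d(X_{i,a})/d_i$. These weights have sum $1$, and by additivity of the link invariant, the new family defines the same character. This proves (3). If (3) holds, and if $W$ is the direct sum of the objects of the family, then $g_n(\chi)\leq\dim\End(W^{\otimes n})\leq d(W)^{2n}$, which is (1).

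The characters with $\gamma=0$ are described by Proposition \ref{reconstruction} and by the computation of the Thoma measure of $\chi_{\mathbf X,\alpha}$. Keep finitely many colours, of total weight $t$, and divide their weights by $t$. By the previous argument, we obtain a modular character $\chi'$. The function $\chi-t^n\chi'$ is non-negative definite on $B_n$, so $|\chi-\chi'|\leq2(1-t^n)$ on this group.

For any extremal character, the numbers $d_i$ of \eqref{thomameasure} are in $\D$, by Proposition \ref{reconstruction} and Corollary \ref{cyclotomic}. Conversely, take parameters as in the statement, and keep the first $r$ indices (all of them if there are fewer). We can write $d_i=d(W_i)$ for these indices in a single unitary modular category, by taking a product. Consider the family of all the simple summands $V$ of the $W_i$'s, with weights $\alpha_i\,d(V)/d_i$ and diagonal phases $\theta_i/\theta_V$. Share the remaining weight, if any, equally between $r$ copies of $\one$, and set all the other phases to $1$. The Thoma measures of these modular characters converge to the given measure as $r$ goes to infinity. A subsequence of the characters converges pointwise. Its limit is multiplicative, hence extremal, and it has the required measure by \eqref{moments}.
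\end{proof}

\begin{remark}
When $\gamma>0$, the theorem gives the Thoma measure but not the whole character. A complete list would have to account for all the normal subgroups $N$ of $B_\infty$ that consist of pure braids. Indeed, the indicator function of $N$ is a character, and it vanishes on $b\otimes b^{-1}$ if $b$ is not pure. So almost all its extremal components are supported by the pure braids, and have $\gamma=1$.
\end{remark}

\subsection{Positive Markov traces}

A \textbf{positive Markov trace} with parameter $z$ is a character of $B_\infty$ such that $\chi(b\sigma_n)=z\,\chi(b)$ for all $n$ and all $b\in B_n$. Taking complex conjugates, one also has $\chi(b\sigma_n^{-1})=\overline z\,\chi(b)$. No polynomial relation is imposed on the generators.

\begin{theorem}\label{mainmarkov}
Let $z\neq0$. The positive Markov traces with parameter $z$ are exactly the mixtures of the modular characters \eqref{modular} such that
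$$\frac{\alpha_i\,\lambda_{ii}\,\theta_{V_i}}{d(V_i)}=z\qquad\text{for all }i.$$
Such a trace exists if and only if $1/|z|\in\D$.
\end{theorem}

\begin{proof}
Replacing $b$ by $b\sigma_n$ multiplies each term of \eqref{modular} by $\alpha_i\lambda_{ii}\theta_{V_i}/d(V_i)$, where $i=w_n$. So these characters and their mixtures are Markov traces. Conversely, let $\chi=\int\psi\,P(d\psi)$ be the extremal decomposition of a positive Markov trace. For $a\in B_m$ and $b\in B_n$, the Markov property applied to $a\otimes b$ reads
$$\int\psi(a)\,\big(\psi(b\sigma_n)-z\,\psi(b)\big)\,P(d\psi)=0.$$
By linearity, we can replace $a$ by $(b\sigma_n)^{-1}-\overline z\,b^{-1}$, and we get $\int|\psi(b\sigma_n)-z\psi(b)|^2P(d\psi)=0$. So almost every $\psi$ is a Markov trace with parameter $z$, and $\mu_\psi=\delta_z$ by \eqref{moments}. By Theorem \ref{mainthoma}, $\psi$ is modular, and the identity $\mu_\psi=\delta_z$ is the condition of the statement.

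This condition implies $\alpha_i=|z|\,d(V_i)$, so $1/|z|=\sum_id(V_i)\in\D$. Conversely, if $1/|z|=\sum_id(V_i)$, the condition can be solved for the $\alpha_i$'s and the $\lambda_{ii}$'s.
\end{proof}

\begin{example}
The fundamental object of $\mathrm{SU}(N)$ at level $\ell-N$ has dimension $\sin(N\pi/\ell)/\sin(\pi/\ell)$. With this single colour, one obtains the positive Jones--Ocneanu traces at roots of unity of \cite{Wen88}.
\end{example}

The theorem also has a consequence for the modular categories themselves.

\begin{corollary}\label{closed}
The countable set $\D$ is closed in $\R$.
\end{corollary}

\begin{proof}
Suppose that $d_k\in\D$ converges to $d$, and choose positive Markov traces with parameters $1/d_k$. A subsequence converges pointwise to a positive Markov trace with parameter $1/d$, so $d\in\D$.
\end{proof}

\subsection{Unitary solutions of the Yang--Baxter equation}

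Let $R$ be a unitary operator on $\C^D\otimes\C^D$ such that $(R\otimes1)(1\otimes R)(R\otimes1)=(1\otimes R)(R\otimes1)(1\otimes R)$. It defines representations of $B_n$ on $(\C^D)^{\otimes n}$, whose normalized traces form a character $\chi_R$ of $B_\infty$. It has been conjectured that the images of these representations are always virtually abelian; see \cite{RW12,GR14}. On the other hand, a fusion category is \textbf{weakly integral} if the squared dimensions of its simple objects are integers. Naidu and Rowell have conjectured that in a weakly integral braided fusion category, $B_n$ acts on each $V^{\otimes n}$ through a finite group \cite{NR11}.

\begin{theorem}\label{yangbaxter}
For any unitary solution $R$, the character $\chi_R$ is modular, and the objects $V_i$ can be taken in a weakly integral fusion subcategory. Consequently, the conjecture of Naidu and Rowell implies that the images of the braid groups under $R$ are virtually abelian.
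\end{theorem}

\begin{proof}
The character $\chi_R$ is multiplicative and $g_n(\chi_R)\leq D^{2n}$, so it is modular. The factor $M$ lies in the infinite tensor product of copies of $\End(\C^D)$, and $\rho$ is the restriction of the tensor shift. Let $\mathcal E_n$ be the conditional expectation onto the first $n$ factors. For $x\in A_n$, Lemma \ref{tower} (1) gives
$$\|\mathcal E_{n+k}(x)\|_2=\|\mathcal E_{n+k}(\rho^k(x))\|_2=\|\mathcal E_n(x)\|_2.$$
Letting $k$ go to infinity, we get $A_n\subset\End((\C^D)^{\otimes n})$, as in \cite{CL21}. So the projections of $A_n$ have rational traces. By Proposition \ref{reconstruction}, $d(Y)\in\Q\,d(X_w)$ for every subobject $Y$ of $X_w$ in $\cC_{\chi_R}$.

Let $F:\cC_{\chi_R}\to\cF_0$ be the tensor functor composed of the two condensations of Section \ref{fibre}. By Theorem \ref{condensation} (3), every subobject of $F(X_w)$ also has its dimension in $\Q\,d(X_w)$. In a fusion category, the dual of a simple object occurs in one of its tensor powers. So, for any $W\in\Irr\cF_0$, the object $W\otimes\overline W$ is contained in some $F(X_w)$. Since it contains $\one$, $d(X_w)$ is rational. Thus the algebraic integer $d(W)^2$ is rational, and $\cF_0$ is weakly integral.

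Suppose that $B_n$ acts on $(\bigoplus_iV_i)^{\otimes n}$ through a finite group. The pure braids that act trivially form a subgroup of finite index. For the braiding twisted by $\lambda$, this subgroup acts by scalars on each product $V_{w_1}\otimes\cdots\otimes V_{w_n}$, so the twisted action has a virtually abelian image. Its kernel is $\{b\,|\,\chi_R(b)=1\}$, which is also the kernel of the action on $(\C^D)^{\otimes n}$.
\end{proof}

\section{Central limit theorem for the characters}\label{clt}

In this last section, $\chi$ is any extremal character, with no condition on $\gamma$. Its restriction to $B_n$ has a unique decomposition
$$\chi_{|B_n}=\int\psi\,\mathbb P_n(d\psi)$$
in extremal characters of $B_n$. When $\chi$ factors through $\sym_\infty$, the measures $\mathbb P_n$ form the usual coherent system on partitions.

For $b\in B_k$ and $1\leq j\leq k$, let $h_{b,j}\in A_1$ be defined by $\tau(h_{b,j}\,a)=\tau(b\,a^{(j)})$ for all $a\in A_1$. By Lemma \ref{tower}, it is the image by $E_1$ of a conjugate of $b$, so it is central in $A_1$. We set
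$$h_b=\sum_{j=1}^k\big(h_{b,j}-\chi(b)\big),$$
which does not depend on the choice of $k$.

\begin{theorem}\label{mainclt}
If $\psi$ has law $\mathbb P_n$, the random variables $\sqrt n\,(\psi(b)-\chi(b))$ converge jointly to a centered gaussian family $(\Delta(b))_{b\in B_\infty}$, with $\Delta(b^{-1})=\overline{\Delta(b)}$ and
$$\mathbb E[\Delta(b)\,\Delta(b')]=\tau(h_b\,h_{b'}).$$
\end{theorem}

\begin{proof}
We use a braided version of Hoeffding's projection method. Let $T_n$ be the conditional expectation of $M$ onto the commutant of $B_n$. On the von Neumann algebra generated by $B_n$, it is the center-valued trace. So the family $(T_n(b))_{b\in B_n}$ has under $\tau$ the law of $(\psi(b))_{b\in B_n}$ under $\mathbb P_n$. For $b\in B_k$ with $k\leq n$, write
$$b=\chi(b)+\sum_{j=1}^k\big(h_{b,j}-\chi(b)\big)^{(j)}+r.$$
By Lemma \ref{tower} (3), the remainder $r\in A_k$ is orthogonal to $a^{(j)}$ for all $a\in A_1$ and $j\leq k$. By Lemma \ref{tower} (2),
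$$T_n(b)-\chi(b)=\frac1n\sum_{j=1}^nh_b^{(j)}+T_n(r).$$
The shifts of the center of $A_1$ commute, and they are independent and identically distributed under $\tau$. By the classical central limit theorem, it suffices to prove that $\|T_n(r)\|_2=O(1/n)$.

For $1\leq j\leq m+1$, let $\partial_j:A_m\to A_{m+1}$ be the conjugation by $\sigma_j\cdots\sigma_m$. This isometry inserts a strand in position $j$; compare \cite{EGK17}. For $i<j$,
\begin{equation}\label{faces}
\partial_j\partial_i=\partial_i\partial_{j-1}\qquad;\qquad\partial_j^*\partial_i=\partial_i\partial_{j-1}^*.
\end{equation}
The first identity follows from the braid relations and from the fact that $\sigma_{m+1}$ commutes with $A_m$. For the second one, notice that $\partial_i(x)=u_{i-1}^{-1}\rho(x)u_{i-1}$. If $v=\sigma_{j-1}\cdots\sigma_{m-1}$, then $u_{i-1}$ commutes with $\rho(v)$, so for $x\in A_m$,
$$\partial_j^*\partial_i(x)=u_{i-1}^{-1}\,E_m\big(\rho(v^{-1}xv)\big)\,u_{i-1}=u_{i-1}^{-1}\,\rho\big(E_{m-1}(v^{-1}xv)\big)\,u_{i-1}=\partial_i\partial_{j-1}^*(x).$$

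For a subset $S\subset\{1,\ldots,n\}$ of size $k$, let $\iota_S:A_k\to A_n$ be the composition of maps $\partial_j$ that inserts strands in the positions outside $S$. The relations \eqref{faces} and $\partial_j^*\partial_j=1$ are those satisfied by the insertion of a dummy variable in a function of independent variables, and they allow us to move all the adjoints to the right. Thus $\iota_{S'}^*\iota_S=\iota_{Q'}\iota_Q^*$, where $Q$ and $Q'$ are the positions of $S\cap S'$ inside $S$ and $S'$. If $|Q|\leq1$, then $\iota_Q^*(r)=0$. Therefore $\iota_S(r)$ and $\iota_{S'}(r)$ are orthogonal unless $|S\cap S'|\geq2$, which happens for a proportion $O(n^{-2})$ of the pairs $(S,S')$. Each $\iota_S(r)$ is conjugate to $r$ under $B_n$, so
$$\|T_n(r)\|_2\leq\Bigg\|\binom nk^{-1}\sum_S\iota_S(r)\Bigg\|_2=O\left(\frac1n\right).\qedhere$$
\end{proof}

\begin{example}
The braid $b_k=\sigma_1\cdots\sigma_{k-1}$ permutes its $k$ strands cyclically, so all the $h_{b_k,j}$'s are equal, and they equal $K^{k-1}$ by \eqref{markovmove}. Hence
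$$\mathbb E[\Delta(b_k)\,\Delta(b_l)]=kl\,\big(\chi(b_{k+l-1})-\chi(b_k)\,\chi(b_l)\big).$$
For the characters of $\sym_\infty$, this is the covariance found in \cite{Mel11}.
\end{example}

\section*{Conclusion}

Three features of the character theory of $\sym_\infty$ carry over to the braid group.
\begin{enumerate}
\item An extremal character has Thoma parameters. The signs become arbitrary phases, and each colour carries a dimension, which lies in a closed set $\D$ of cyclotomic integers.
\item When $\gamma=0$, the character is obtained by colouring the strands independently. Any finite set of colours is described by a unitary modular category and a matrix of phases, which take the place of the super vector spaces.
\item The fluctuations on $B_n$ are gaussian, and at order $1/\sqrt n$ they come from a sum of independent variables attached to the strands.
\end{enumerate}
We have not described the characters with $\gamma>0$ beyond their colours and their fluctuations, nor decided when two sets of data in \eqref{modular} give the same character. Corollary \ref{closed} also raises a question. The familiar limit points of $\D$ come from quantum groups of growing level, as in $2\cos(\pi/\ell)\to2$, and they are approached from below. Is $\D$ well-ordered? The constant $\delta$ in the proof of Proposition \ref{gap} tends to $0$ along these sequences, so an answer would seem to require a description of the categories that are close to being symmetric.

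\end{document}
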